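\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bY}{\mathbb{Y}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Branch groups of type $\FP_\infty$}
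\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every finitely generated residually finite group $G$ embeds in a just infinite branch group $\Gamma$ of type $\FP_\infty$ in such a way that non-conjugate elements stay non-conjugate. The group $\Gamma$ can be chosen with solvable word problem exactly when $G$ has solvable word problem and is effectively residually finite. This yields a branch group of type $\FP_\infty$ with solvable word problem and unsolvable conjugacy problem, and answers a question of Bishop and Schesler.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Branch groups go back to the torsion groups of Grigorchuk~\cite{Gri80} and of Gupta and Sidki~\cite{GS}, and they form one of the basic classes of just infinite groups~\cite{Gri00}. Their subgroups are as varied as residual finiteness permits. Kionke and Schesler~\cite{KS} embedded every finitely generated residually finite group in a finitely generated branch group. Bishop and Schesler~\cite{BS} showed that one can use a \emph{Frattini embedding}, that is, one under which non-conjugate elements stay non-conjugate. They deduced that a branch group with solvable word problem can have unsolvable conjugacy problem.

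Much less is known about finiteness properties beyond finite generation. Recall that $\Gamma$ is of type $\FP_n$ if the $\Z\Gamma$-module $\Z$ has a projective resolution that is finitely generated in degrees at most $n$, and of type $\FP_\infty$ if this holds for all $n$. The classical branch groups are not finitely presented, and Bartholdi, Grigorchuk and \v{S}uni\'{k}~\cite{BGS} ask whether any branch group is. The first Grigorchuk group has an infinitely generated Schur multiplier~\cite{Gri99}, so it is not even of type $\FP_2$, and we know of no branch group of type $\FP_2$ in the literature. One might expect a homological obstruction, since a branch group is virtually a product of arbitrarily many infinite groups and every level of the tree tends to contribute homology. Our main result shows that there is none, in any degree.

\begin{theoremx}\label{thm:A}
Every finitely generated residually finite group $G$ admits a Frattini embedding into a just infinite branch group $\Gamma$ of type $\FP_\infty$.
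\end{theoremx}

Leary~\cite{Leary} embedded every countable group in a group of type $\FP_2$. Bartholdi and Mikhailov~\cite{BM}, using an argument from~\cite{OAI}, recently improved this to $\FP_\infty$. Their overgroups contain all finitely presented groups and so are not residually finite. Every countable residually finite group embeds in a finitely generated residually finite group~\cite{Wilson}, and there are continuum many of the latter. Hence Theorem~\ref{thm:A} has the following consequence.

\begin{corollary}
Every countable residually finite group embeds in a residually finite group of type $\FP_\infty$. There are continuum many isomorphism types of branch groups of type $\FP_\infty$.
\end{corollary}

Following Rauzy~\cite{Rauzy}, a finitely generated group is \emph{effectively residually finite} if there is an algorithm that turns a word for a non-trivial element into a homomorphism to a finite group in which this element survives.

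\begin{theoremx}\label{thm:B}
For a finitely generated group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ has solvable word problem and is effectively residually finite.
\item $G$ embeds in a finitely generated branch group with solvable word problem.
\item $G$ admits a Frattini embedding into a just infinite branch group of type $\FP_\infty$ with solvable word problem.
\end{enumerate}
\end{theoremx}

The implication from (1) to (2) is due to Bishop and Schesler. They ask whether (2) holds for all finitely generated residually finite groups with solvable word problem. Rauzy~\cite{Rauzy} constructed such a group that is not effectively residually finite, so the answer is negative. On the other hand, Miller's finitely presented residually finite group with unsolvable conjugacy problem~\cite{Miller} satisfies (1), which gives the following.

\begin{corollary}
There is a just infinite branch group of type $\FP_\infty$ with solvable word problem and unsolvable conjugacy problem.
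\end{corollary}

Our method is homological, and we do not prove that any of our groups is finitely presented.

\begin{question}
Is there a branch group of type $\mathrm F_\infty$?
\end{question}

The group $\Gamma=\Gamma_0$ will satisfy $\Gamma_j=\Gamma_{j+1}\wr_{X_j}W_j$ for finite permutation groups $W_j$ of unbounded degree. It suffices to make $\Gamma_j$ of type $\FP_{n(j)}$ with $n(j)\to\infty$. This forces the $W_j$ to have less and less homology, and Section~\ref{sec:finite} constructs such groups. The central step is in Section~\ref{sec:models}. There we find a complex with polynomially many cells in $m$ which, up to homology with local coefficients in a range, models a wreath product of \emph{every} suitable complex with exponentially many cells in $m$. A level of the tree can therefore be fixed before the much larger next level is known. In Section~\ref{sec:construction} we use this freedom to make the limit aspherical and its action on the tree faithful.

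Several ideas are borrowed. Gaining homological finiteness from quotients with acyclic kernel goes back to Bestvina and Brady~\cite{BB} and to Leary. The weight argument in Section~\ref{sec:finite} is modelled on Quillen's~\cite{Quillen}. Block complexes are a finite form of cellular approximation~\cite{Dror}. Lemma~\ref{lem:digits} combines the commutator trick for branch groups~\cite{Segal} with the additivity argument of~\cite{BDH}, which also underlies~\cite{BM}. Levels that describe ever larger levels occur in the tilings of~\cite{DRS}.

\subsection*{Notation}
A space or group is \emph{$n$-acyclic} if its reduced integral homology vanishes in degrees at most $n$. A map $Y\to Y'$ of connected spaces is an \emph{$n$-equivalence} if $H_i(Y',Y;L)=0$ for all $i\le n$ and all local systems $L$. Equivalently, its homotopy fibre is $(n-1)$-acyclic. Such maps are preserved by composition, finite products, homotopy pullbacks, homotopy colimits and Borel constructions $Y_{hA}=Y\times_AEA$.

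A level transitive group of automorphisms of a spherically homogeneous rooted tree is a \emph{branch group} if, on every level, the rigid stabilizers of the vertices generate a subgroup of finite index; see~\cite{BGS}. A \emph{mitosis} of a group $H$ is an overgroup generated by $H$ and two elements $s,d$ such that $H$ commutes with $H^s$ and $h^d=hh^s$ for all $h\in H$. A group containing a mitosis of each of its finitely generated subgroups is acyclic~\cite{BDH}.

\section{Finite groups with little homology}\label{sec:finite}

\noindent Milgram~\cite{Milgram} showed that $M_{23}$ is $4$-acyclic. We need finite groups that are acyclic in an arbitrary range.

\begin{proposition}\label{prop:finite}
Let $E$ be a finite group and $n\ge2$. There is a non-trivial $n$-acyclic finite group $A$ that contains $E$ as a core-free subgroup and is generated by subgroups isomorphic to $\Alt(5)$.
\end{proposition}

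\subsection{Polynomial functors}
Put $N=n+1$. Call $c\in\mathbb N$ \emph{good} for a prime $p$ if $p\nmid c$ and $c$ divides no sum of at least one and at most $N$ powers of $p$. Fix such $p$ and $c$, a power $q$ of $p$, and a primitive $c$-th root of unity $\zeta$. Put $\cO=\Z_p[\zeta]/q$ and $C=\langle\zeta\rangle$.

In this section $\cF$ denotes a functor from finite $\Z/q$-modules to finite abelian $p$-groups with $\cF(0)=0$ that is polynomial of degree at most $N$. This means that the maps induced on $\mathrm{Hom}$ groups, extended linearly to their group rings, vanish on the $(N+1)$-st power of the augmentation ideal. Examples are $X\mapsto H_j(K(X,k);\Z)$ for $1\le j\le N$, see~\cite{EM}, and their composites with additive functors.

\begin{lemma}\label{lem:weights}
Let $Y$ be a finite $\cO$-module and let $C$ act trivially on $X$. Then $C$ fixes no non-zero element of $\ker(\cF(X\oplus Y)\to\cF(X))$.
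\end{lemma}
\begin{proof}
Let $\mathfrak a$ be the augmentation ideal of the group ring $\Z_p[\cO]$ of the additive group $\cO$. Then $\mathfrak a^j/\mathfrak a^{j+1}$ is a quotient of $\cO^{\otimes j}$. The eigenvalues of $\zeta$ on $\cO^{\otimes j}/p$ have the form $\zeta^u$, where $u$ is a sum of $j$ powers of $p$. So $C$ has no invariants in $\mathfrak a^j/\mathfrak a^{j+1}$ for $1\le j\le N$, and the invariant element $c^{-1}\sum_{\lambda\in C}[\lambda]-[0]$ lies in $\mathfrak a^{N+1}$. Applying $\lambda\mapsto\cF(\id\oplus\lambda)$, we see that averaging over $C$ equals $\cF(\id\oplus0)$.
\end{proof}

Suppose that $Y\ne0$ is also free over $\Z/q$. The group $Y\rtimes C$ acts on the module $\Aff(Y)=\Z/q\oplus Y^*$ of affine functions on $Y$ and fixes the constants.

\begin{lemma}\label{lem:affine}
Let $Y_1,\dots,Y_d$ be such modules and let $R=\prod_i(Y_i\rtimes C)$ act trivially on $X$. Then $H_a\bigl(R;\cF(X\otimes\Aff(Y_1)\otimes\dots\otimes\Aff(Y_d))\bigr)=0$ for $a<d$.
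\end{lemma}
\begin{proof}
Let $d=1$. Write $\cF(X\otimes\Aff(Y_1))=\cF(X)\oplus\cF'$, where $\cF'$ is the kernel of evaluation at $0$. By Lemma~\ref{lem:weights}, $\cF'$ vanishes in the coinvariants. Choose $f\in Y_1^*$ and $y\in Y_1$ with $f(y)=1$. For $t\in\cF(X)$, the image of $t$ under $x\mapsto x\otimes f$ lies in $\cF'$, and its translate by $y$ lies in $t+\cF'$. Hence $t$ vanishes in the coinvariants too.

In general, the functors $X\mapsto H_b(Y_d\rtimes C;\cF(X\otimes\Aff(Y_d)))$ are again of the type considered, and the one with $b=0$ is zero. The claim follows by induction from the Lyndon--Hochschild--Serre spectral sequence.
\end{proof}

\subsection{Killing a cohomology class}
For $z\in H^k(Q;M)$ let $\Fib(z)\to BQ$ be the fibration with fibre $K(M,k-1)$ classified by $z$. Put $d=N+1$.

\begin{lemma}\label{lem:kill}
Let $Q$ be a finite group with a central subgroup $Z\cong(\Z/c)^D$. Let $M$ be a $Q/Z$-module of $p$-power order and $z\in H^k(Q;M)$, where $k\ge2$ and $D\ge(k-2)d$. There is a finite group $Q'$, mapping onto $Q$ with kernel a $p$-group, and a map $BQ'\to\Fib(z)$ that is an isomorphism on $H_i(-;\Z_{(p)})$ for $i\le n$. A subgroup of $Z$ isomorphic to $(\Z/c)^{D-(k-2)d}$ lifts to a central subgroup of $Q'$. Every $E\le Q$ with $E\cap Z=1$ and $z|_E=0$ lifts to $Q'$.
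\end{lemma}
\begin{proof}
For $k=2$ take the extension defined by $z$. The group $Z$ lifts centrally because its order is prime to $p$ and it acts trivially on $M$.

Let $k\ge3$ and choose $q$ with $qM=0$. Write $Z=C_1\times\dots\times C_d\times Z'$ with $C_i\cong C$. Let $Y_i$ be the $Q$-module induced from the $Z$-module $\cO$ on which $C_i$ acts as $C$ and the other factors act trivially. Put $Q_1=(\prod_iY_i)\rtimes Q$. In this group $R=\prod_i(Y_i\rtimes C_i)$ is normal and $Z'$ is central. Let $I\supseteq M$ be the coinduced module of functions $Q/Z\to M$. Using the constant functions, embed $I$ in the $Q_1/Z'$-module
\[J=I\otimes\Aff(Y_1)\otimes\dots\otimes\Aff(Y_d).\]
Since $H^k(Q;I)=H^k(Z;M)=0$, the inflation $z_1$ of $z$ to $Q_1$ is the coboundary of some $z'\in H^{k-1}(Q_1;J/M)$. The restrictions of $I$ and $J$ to $E$ are coinduced from the trivial group, so $z'|_E=0$. By induction it suffices to show that
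\[\Fib(z')\to\Fib(z_1)\to\Fib(z)\]
are homology isomorphisms in degrees at most $n$.

The first map has fibre $K(J,k-2)$. By the Serre spectral sequences of this map and of $\Fib(z_1)\to BQ_1$, we need that
\[H_a\bigl(Q_1;H_b(K(M,k-1);H_j(K(J,k-2)))\bigr)=0\qquad(a\le N,\ 1\le j\le N).\]
As $R$ is normal and acts trivially on $M$ and $I$, this follows from Lemma~\ref{lem:affine}. The second map has fibre $B(\prod_iY_i)$. By Lemma~\ref{lem:weights}, the central $p'$-subgroup $\prod_iC_i$ of $Q$ has no invariants in $H_b(K(M,k-1);H_j(\prod_iY_i))$ for $1\le j\le N$. These modules therefore have no $Q$-homology.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
We may assume that $\Alt(5)\le E$. A finite group $H$ has a mitosis inside $\Sym(H\times H)$, so $E$ lies in an acyclic locally finite group. Hence there are finite groups $E=E_0\le\dots\le E_n$ such that each inclusion is null-homotopic on reduced chains in degrees at most $n$. Choose $S=\Alt(w)$ properly containing $E_n$.

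Choose primes $b>\max(w,N)$ and $a\equiv1\bmod b$. For a prime $p\le b$ put $c(p)=(p^a-1)/(p-1)$. This is good for $p$. Indeed, carrying cyclically modulo $p^a-1$ turns a sum of $j$ powers of $p$ into a number in $[1,p^a-1]$ with digit sum at most $j$, whereas the multiples of $c(p)$ in this range have digit sum at least $a$. Every prime divisor $\ell$ of $c(p)$ satisfies $\ell\equiv1\bmod a$, so $c(\ell)=a$ is good for $\ell$. Finally, $c(a)=b$ is good for $a$. Let $\Pi$ be the finite set of all these primes $p$, $\ell$ and $a$. For $p\in\Pi$, the prime divisors of $c(p)$ lie in $\Pi$ and exceed $w$.

For $c=c(p)$ let $U\le(\Z/c)^w$ be the $S$-module of vectors with sum zero. It has no coinvariants and the standard form on it is non-degenerate. Let $\mathrm{He}_c=U\times U\times\Z/c$ be the associated Heisenberg group, and put
\[Q_0=\Bigl(\prod_{p\in\Pi}\mathrm{He}_{c(p)}^{\,n^2d}\Bigr)\rtimes S.\]
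This group is perfect, and all prime divisors of its order lie in $\Pi$.

Fix $p\in\Pi$. Start with $Q=Q_0$ and its central subgroup $(\Z/c(p))^{n^2d}$, and do the following for $k=2,\dots,n$. Assume that $Q$ is perfect, is $(k-1)$-acyclic at $p$, and contains a lift of $E_{n-k+2}$. Let $M$ be the $p$-part of $H_k(Q)$ and let $z\in H^k(Q;M)$ be the tautological class. It vanishes on $E_{n-k+1}$. By the Hurewicz theorem, the fibre of $z\colon BQ^+\to K(M,k)$ is $k$-connected at $p$, so $\Fib(z)$ is $k$-acyclic at $p$. Replace $Q$ by the group $Q'$ of Lemma~\ref{lem:kill}. It is again perfect, since $H_1$ changes only at $p$.

We end with a group $Q_p$ that is $n$-acyclic at $p$, contains a lift of $E$, and maps onto $Q_0$ with kernel a $p$-group. Let $A$ be the fibre product of the $Q_p$ over $Q_0$. It has the homology of $Q_p$ at each $p\in\Pi$, so it is $n$-acyclic, and $E$ lifts to it. As $A$ is perfect and maps onto $S$ with solvable kernel, it is normally generated by $\Alt(5)\le E$. As $E$ maps isomorphically onto a proper subgroup of the simple group $S$, it is core-free.
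\end{proof}

\section{Block complexes}\label{sec:blocks}

\noindent From now on spaces are pointed simplicial sets and homotopy colimits are pointed. A map into $Y$ may be given as a simplicial map into Kan's $\Ex^tY$, that is, as a map that becomes simplicial after $t$ barycentric subdivisions.

\subsection{Blocks}
Map the free group $F=\langle x,y\rangle$ onto $\Alt(5)$. The kernel contains words in $x[F,F]$ and in $y[F,F]$. Multiply them by products of the commutators $[x^{30i},y^{30i}]$ over long disjoint ranges of $i$. This gives a $C'(1/6)$ presentation of a group $P$ that maps onto $\Alt(5)$. Its presentation complex is acyclic and aspherical, and $P$ is residually finite by~\cite{Wise,Agol}. Fix a finite one-vertex simplicial set $K$ of this homotopy type.

To attach a \emph{$k$-block} is to attach $\Delta^k\times K$ along a simplicial map defined on $\partial\Delta^k\times K\cup\Delta^k\times *$. Thus a $0$-block is a wedge summand $K$. A \emph{block complex} is obtained from a point by attaching blocks in a specified order. It has one vertex, it is acyclic, and its fundamental group is generated by its $0$-blocks. Its \emph{subcomplexes} are always taken to be unions of blocks.

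Let $U$ be a finite block complex. A block complex $D$ \emph{over} $U$ is obtained from $U$ by attaching finitely many blocks. The \emph{carrier} of a block or simplex is the smallest subcomplex containing it and $U$. The \emph{width} of $D$ is the largest number of blocks outside $U$ in a carrier.

Call a space \emph{$n$-admissible} if it has finite skeleta, is $n$-acyclic, and its fundamental group is generated by homomorphic images of $P$. Fix $n\ge2$ and put $\kappa_0=(n+1)2^n$.

\begin{lemma}\label{lem:approx}
Let $Y$ be $n$-admissible and let $D_0$ be a block complex over $U$.
\begin{enumerate}
\item Every map $D_0\to Y$ extends to an $n$-connected map $D\to Y$, where $D$ arises from $D_0$ by attaching finitely many blocks of dimension less than $n$, and the width grows by at most $\kappa_0$.
\item There is a number $c_n$, depending only on $n$, with the following property. If $D_0=U$, then $D$ can be chosen so that the inclusion of any union of at most $n$ carriers factors, up to homotopy relative to $U$, through the wedge $U\vee K^{\vee c_n}$.
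\end{enumerate}
\end{lemma}
\begin{proof}
(1) We work in rounds $0,\dots,n$ and write $D$ for the current complex. In round $0$ we add $0$-blocks to make the map onto $\pi=\pi_1Y$.

The other rounds use the following operation. Let $T$ be a triangulated $k$-sphere with base vertex $v$, let $f\colon T\to D$ be simplicial with a chosen null-homotopy in $Y$, and let $u$ be a $0$-block. Attach $T\times K$ along $T\vee K$ by $f$ and $u$. The map to $Y$ extends, since $T\vee K\to\mathrm{Cone}(T)\vee K\simeq K$ extends over $T\times K$. The operation adds a block for each simplex $\sigma\ne v$ of $T$. Its carrier consists of the blocks of the faces of $\sigma$ and the carrier of $f(\sigma)$. In each round $f$ and $u$ are taken from earlier rounds and $k<n$, so a round increases the width by at most $2^n$.

In round $1$ let $f$ run over finitely many normal generators of $\ker(\pi_1D\to\pi)$, and $u$ over all $0$-blocks. Afterwards $\pi_1D$ is a perfect central extension of $\pi$. It equals $\pi$ because $H_2(\pi)=0$.

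Before round $k+1$, where $1\le k<n$, the map is $k$-connected and an isomorphism on $\pi_1$. The module $M=H_{k+1}(Y,D;\Z\pi)=\pi_{k+1}(Y,D)$ is finitely generated, and its coinvariants are $H_{k+1}(Y,D;\Z)=0$. Represent generators $\mu$ of $M$ by spheres $f$ with null-homotopies, and let $u$ run over all $0$-blocks. The operation kills $(g-1)\mu$ for all $g$ in the image of $\pi_1u$. It suffices to check this for the pair $(\mathrm{Cone}(T)\vee K,T\vee K)$, where it turns $\Z P\mu$ into the trivial module $H_k(T\times\widetilde K)=\Z$. So $M$ is replaced by a quotient with trivial action, which is zero.

(2) In every operation we replace the given triangulation $T_0$ by a fine subdivision $T$, and the given map $f_0$ by $f_0\lambda$. Here $\lambda\colon T\to T_0$ sends a vertex to a vertex of $T_0$ at which its barycentric coordinate is largest, and the vertices of $T$ are ordered compatibly. Given $N$, we can choose $T$ so fine that $\lambda$ maps every connected union of at most $N$ simplices into a single simplex. In round $t$ we do this for $N=3^{n-t}n$.

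Let $D^t$ be the complex after round $t$, and let $Z\subseteq D^t$ be a union of at most $N$ carriers. We show by induction that its inclusion factors through a wedge of $U$ and a bounded number of copies of $K$. This is clear for $t=0$. For $t>0$, the blocks of round $t$ in $Z$ come from at most $N$ closed simplices in the spheres $T$. Each component of their union is mapped by $\lambda$ into a simplex $\sigma$ of $T_0$. Let $Z'$ be the union of $Z\cap D^{t-1}$ and the carriers of these simplices $f_0(\sigma)$. It is a union of at most $3N$ carriers.

Let $D^\flat$ be built like $D^t$, but with the spheres $T_0$. Then $\lambda\times\id$ gives a homotopy equivalence $D^t\to D^\flat$ relative to $D^{t-1}$. On $Z$ it factors through the space obtained from $Z'$ by attaching one copy of $\sigma\times K$ for each component, along $\sigma\times*$, and also along $v\times K$ if the component contains $v$. Relative to $Z'$, this space is homotopy equivalent to a wedge of $Z'$ and at most $N$ copies of $K$. Now apply the induction hypothesis to $Z'$.
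\end{proof}

\begin{lemma}\label{lem:local}
Consider a family of diagrams $F$ of $n$-admissible spaces on finite posets $\cI$ with least element $0$ and $F(0)=U$. Assume that chains have at most $h$ elements and that the restrictions $F|_{\cI_{\le i}}$ fall into finitely many isomorphism types. There are constants $c$ and $t$ such that each $F$ admits an $n$-equivalence $D\to\Ex^t\hocolim F$ relative to $U$. Here $D$ has width at most $h\kappa_0$ and at most $c|\cI|$ blocks outside $U$, all of dimension less than $n$.
\end{lemma}
\begin{proof}
Put $Y_i=\hocolim F|_{\cI_{\le i}}\simeq F(i)$ and $D_0=U$. For $i>0$, apply Lemma~\ref{lem:approx}(1) to $\bigcup_{l<i}D_l\to Y_i$ to obtain $D_i\to Y_i$. The unions $D=\bigcup_iD_i$ and $\bigcup_iY_i$ are homotopy colimits, so the resulting map is an $n$-equivalence. We fix one solution for each isomorphism type of extension problem. By induction on the height of $i$, only finitely many types occur in the whole family. This gives $c$ and $t$.
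\end{proof}

\subsection{An acyclic envelope}

\begin{lemma}\label{lem:envelope}
Let $G$ be finitely generated and residually finite. There are finitely generated residually finite groups $G=\Lambda^0\le\Lambda^1\le\cdots$ with $\Lambda^i*P\le\Lambda^{i+1}$ whose union $\Lambda$ is acyclic and generated by images of $P$, and such that $G\le\Lambda$ is a Frattini embedding.
\end{lemma}
\begin{proof}
Let $H$ be finitely generated and residually finite, and let $F_5$ be free on $x_1,\dots,x_5$. Consider the automorphisms $h_i\colon x_i\mapsto hx_i$ for $h\in H$ and $d_{ij}\colon x_j\mapsto x_ix_j$ of $H*F_5$. They fix $H$ and the other letters and act on the right. Let $M(H)$ be generated by them and the group $\Alt(5)$ permuting the letters, and embed $H$ by $h\mapsto h_1$. Then $M(H)$ is finitely generated, and residually finite by~\cite{Baumslag}. We have
\[d_{12}h_1d_{12}^{-1}=h_1h_2,\qquad d_{12}^{-1}d_{23}d_{12}d_{23}^{-1}=d_{13}.\]
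So $M(H)$ contains a mitosis of $H$. Modulo the normal closure of $\Alt(5)$ all $d_{ij}$ coincide. They are therefore trivial there, and so are the $h_i$. Thus $M(H)$ is generated by images of $P$.

The mapping torus of $h_1$ is a multiple HNN extension of $H\times\langle t\rangle$ in which $x_1$ conjugates $t$ to $th$ and the other $x_i$ centralize $t$. The elements of $H\times\langle t\rangle$ conjugate to $t$ in it are $t$ and the $th'$ with $h'$ conjugate to $h$ in $H$. An element of $M(H)$ conjugating $h_1$ to $k_1$ induces an isomorphism of mapping tori that fixes $H$ and $t$. Hence $H\le M(H)$ is a Frattini embedding. Now put $\Lambda^{i+1}=M(\Lambda^i*P)$.
\end{proof}

Run the proof of Lemma~\ref{lem:approx}(1) for $Y=B\Lambda$ through infinitely many rounds, using all homomorphisms $P\to\Lambda$ and all spheres. The result is a countable block complex $U_\infty$ that is a $K(\Lambda,1)$ and has a $0$-block for each homomorphism $P\to\Lambda$.

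\section{Small models for wreath products}\label{sec:models}

\subsection{Powers of an acyclic space}
The next lemma says that, for an acyclic target, functions of many variables are approximated by functions of few variables.

\begin{lemma}\label{lem:digits}
Let $Z$ be a connected acyclic space and let $X=\prod_{i\in I}X_i$ be a finite product of non-empty finite sets. For $S\subseteq I$ put $X_S=\prod_{i\in S}X_i$. If $\rho\ge2^n-1$, then
\[L_\rho(Z)=\hocolim_{|S|\le\rho}Z^{X_S}\longrightarrow Z^X\]
is an $n$-equivalence.
\end{lemma}
\begin{proof}
Let $F_\rho(Z)$ be the homotopy fibre and let $\pi=\pi_1Z$. We prove by induction on $k$, for all $Z$ and $X$, that $F_\rho(Z)$ is $k$-acyclic for $\rho\ge2^{k+1}-1$. An iterated commutator of elements of $\pi^X$ supported on the sets $\{y\mid y_i=x_i\}$, $i\in I$, is supported at $x$. As $\pi$ is perfect, $\pi_1L_\rho(Z)\to\pi^X$ is onto for $\rho\ge1$. This is the case $k=0$.

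Let $k\ge1$ and $\rho\ge2^k-1$. The space $L_{\rho+1}(Z)$ arises from $L_\rho(Z)$ by homotopy pushouts along the maps $\hocolim_{S'\subsetneq S}Z^{X_{S'}}\to Z^{X_S}$ with $|S|=\rho+1$. These are $k$-equivalences by induction. So $H_kF_\rho(Z)\to H_kF_{\rho+1}(Z)$ is onto, and it suffices to show that the $\pi^X$-module $M=H_kF_{2\rho+1}(Z)$ is zero.

If $Z=Z_1\times Z_2$, then the inclusion $L_\rho(Z)\to L_{2\rho}(Z)$ factors over $Z^X$ through $L_\rho(Z_1)\times L_\rho(Z_2)$, by the diagonal followed by $(S,S')\mapsto S\cup S'$. By induction and the K\"unneth formula, the induced map on $H_k$ of the fibres factors through $H_kF_\rho(Z_1)\oplus H_kF_\rho(Z_2)$.

Now let $x,x'\in X$ differ in the coordinate $i$. Write $L'$ for the construction with index set $I\setminus\{i\}$. Up to homotopy over $Z^X$, the inclusion $L_\rho(Z)\to L_{2\rho+1}(Z)$ factors as
\[L_\rho(Z)\to L'_\rho(Z^{X_i})\to L'_{2\rho}(Z^{X_i})\to L_{2\rho+1}(Z),\]
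by $S\mapsto S\setminus\{i\}$ and $S\mapsto S\cup\{i\}$. Split off the factor of $Z^{X_i}$ indexed by $x_i$ and apply the previous paragraph. We get $\mathfrak a_x\mathfrak a_{x'}M=0$, where $\mathfrak a_x$ is the augmentation ideal of the copy of $\pi$ at $x$.

Evaluation at $x$ gives a map $L_{2\rho+1}(Z)\to Z$. Its fibre is acyclic, being a homotopy colimit of powers of $Z$. This fibre in turn fibres over the acyclic space $Z^{X\setminus\{x\}}$ with fibre $F_{2\rho+1}(Z)$. The Serre spectral sequence shows that $M$ has no coinvariants under $\pi^{X\setminus\{x\}}$. That is, $M=\sum_{x'\ne x}\mathfrak a_{x'}M$. Hence $\mathfrak a_xM=0$ for every $x$, and so $M=0$.
\end{proof}

\subsection{The spaces $Y(m)$}\label{subsec:Y}
Fix $n\ge2$, a finite block complex $U$, a group $A$ as in Proposition~\ref{prop:finite}, and a faithful transitive $A$-set $\Xi$. Put
\[\rho=2^n,\qquad\kappa=(n+2\rho+1)\kappa_0,\qquad[n]=\{1,\dots,n\}.\]
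For $m\ge1$ the set of \emph{digits} is $I=([n]\times[m])\sqcup\{*\}$, and $\{i\}\times[m]$ is the $i$-th \emph{track}. Put $\Omega=A^m$. The group $W=A^I=\Omega^n\times A$ acts faithfully and transitively on $X=\Omega^n\times\Xi$. We regard $X$ as a product over $I$ and write $x_i\in\Omega$ for the $i$-th track of $x\in X$.

For $\tau\subseteq[n]$, a \emph{$\tau$-pattern} is a block complex over $U$, with new blocks of dimension less than $n$, written as a union of $U$ and subcomplexes $Z_i\supseteq U$, $i\in\tau$. Each $Z_i$ must have at most $\kappa$ blocks outside $U$. Isomorphisms of patterns respect $U$, the $Z_i$, the order of the blocks and their characteristic maps. So they are unique, and there are finitely many isomorphism types.

Let $Z(\tau)$ be the product of one pattern of each type. A $\tau$-pattern contains a $\tau'$-pattern for every $\tau'\subseteq\tau$. Projection to the type of the latter, followed by the inclusion, defines the components of a map $Z(\tau')\to Z(\tau)$. This makes $Z$ a functor with $Z(\emptyset)=U$.

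Let $\cI$ be the poset of triples $(\tau,S,C)$, ordered by inclusion, where $\tau\subseteq[n]$, the sets $S,C\subseteq I$ have at most $\rho$ elements, and $C$ avoids the tracks in $\tau$. Define
\[F(\tau,S,C)=\bigl(Z(\tau)^{X_S}\bigr)_{hA^C},\qquad Y(m)=\hocolim_{\cI}F.\]
The spaces $F(\tau,S,C)$ and $Y(m)$ are $n$-admissible. The space $Y(m)$ contains $F(\emptyset,\emptyset,\emptyset)=U$ and $F(\emptyset,\emptyset,\{*\})=U\times BA$. Lemma~\ref{lem:local} applies to the family of all $m$. It gives $n$-equivalences
\begin{equation}\label{eq:D}
D(m)\to\Ex^tY(m)
\end{equation}
relative to $U$, where $D(m)$ has width at most $\kappa$ and at most $c\,m^{2\rho}$ new blocks, with $c$ and $t$ independent of $m$.

\subsection{Namings}
Let $D$ be any block complex over $U$ of width at most $\kappa$ whose new blocks have dimension less than $n$. A \emph{naming} of $D$ consists of functions $\nu_1,\dots,\nu_n$ on $\Omega$ whose values are carriers or $U$, such that each $\nu_i$ attains every carrier. A naming exists if $D$ has at most $|A|^m$ new blocks.

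For $x\in X$ the complex $D_\tau(x)=U\cup\bigcup_{i\in\tau}\nu_i(x_i)$ is a $\tau$-pattern, so there is a projection $Z(\tau)\to D_\tau(x)$. Together with the maps $X\to X_S$ we obtain
\begin{equation}\label{eq:eval}
Z(\tau)^{X_S}\to Z(\tau)^X\to\prod_{x\in X}D_\tau(x)\subseteq D^X.
\end{equation}
These maps are $A^C$-equivariant, because $C$ avoids the tracks in $\tau$. They define a simplicial map $Y(m)\to(D^X)_{hW}$ that restricts to the diagonal on $U$. Note that $Y(m)$ does not depend on $D$.

\begin{proposition}\label{prop:model}
For every naming, $Y(m)\to(D^X)_{hW}$ is an $n$-equivalence.
\end{proposition}
\begin{proof}
Put $\Pi_\tau=\prod_xD_\tau(x)$. The map $Z(\tau)^X\to\Pi_\tau$ is a projection with acyclic fibre. By Lemma~\ref{lem:digits}, taking the colimit over $S$ first gives an $n$-equivalence
\[Y(m)\to\hocolim_{(\tau,C)}(\Pi_\tau)_{hA^C}.\]
We enlarge the index by a set $\upsilon\subseteq[n]\setminus\tau$ containing all tracks that meet $C$. This does not change the homotopy colimit, because forgetting $\upsilon$ has a left adjoint. Let $W_\upsilon=\Omega^\upsilon\times A$. The union of the $BA^C$ in $BW_\upsilon$ contains the $\rho$-skeleton. So taking the colimit over $C$ gives an $n$-equivalence to
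\begin{equation}\label{eq:tracks}
\hocolim_{\tau\cap\upsilon=\emptyset}(\Pi_\tau)_{hW_\upsilon}.
\end{equation}

Let $J$ be the poset of partial functions $\sigma$ from $[n]$ to $\Omega$. Put
\[\Pi_\sigma=\prod_x\Bigl(U\cup\bigcup_{i\in\operatorname{dom}\sigma}\nu_i(\sigma_i^{-1}x_i)\Bigr)\subseteq D^X,\]
so that $w\Pi_\sigma=\Pi_{w\sigma}$ for $w\in W$. The poset $J$ is the $n$-th power of $\{\emptyset\}\cup\Omega$. For an $\Omega$-equivariant diagram $\Theta$ on this factor, $(\hocolim\Theta)_{h\Omega}$ is the homotopy pushout of $\Theta(\emptyset)_{h\Omega}\leftarrow\Theta(\emptyset)\to\Theta(1)$. Applying this to each track identifies~\eqref{eq:tracks} with $(\hocolim_J\Pi_\sigma)_{hW}$.

It remains to show that $\hocolim_J\Pi_\sigma\to D^X$ is an $n$-equivalence. Filter by the skeleta of the product cell structure. A cell $e$ of dimension $d$ contributes to the relative homology the reduced homology of $J_e=\{\sigma\mid e\subseteq\Pi_\sigma\}$, shifted up by $d+1$. Let $d'\le d$ be the number of factors of $e$ outside $U$. If $d'=0$, then $J_e=J$ is contractible.

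Otherwise $J_e$ is an intersection of $d'$ posets of the form $J(V)=\{\sigma\mid\sigma\cap V\ne\emptyset\}$, where $V\subseteq[n]\times\Omega$ meets each $\{i\}\times\Omega$. The poset $J(V)$ retracts by $\sigma\mapsto\sigma\cap V$ onto the face poset of a join of $n$ non-empty sets, so it is $(n-2)$-acyclic. Moreover $J(V)\cup J(V')=J(V\cup V')$. By induction and the Mayer--Vietoris sequence, an intersection of $d'$ such posets is $(n-1-d')$-acyclic. Hence $e$ contributes nothing in degrees at most $n$.
\end{proof}

The construction is local in the following sense, as one reads off from~\eqref{eq:eval}.

\begin{lemma}\label{lem:locality}
Let $f\colon T\to Y(m)$ be simplicial, where $T$ has at most $L$ simplices. There is a set $\Sigma$ of at most $2\rho L$ digits such that $f$ lands in the part of $Y(m)$ indexed by the triples with $S,C\subseteq\Sigma$. Let $O\subseteq X$ be an $A^\Sigma$-orbit and let $Z_O$ be the union of the $\nu_i(x_i)$ with $x\in O$. Then the induced map from this part to $(D^O)_{hA^\Sigma}$ lands in $(Z_O^{\,O})_{hA^\Sigma}$. It depends only on $Z_O$ and on these values of the naming. \qed
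\end{lemma}

\section{Constructing the branch group}\label{sec:construction}

\noindent We fix a finitely generated residually finite group $G$, together with $\Lambda$ and $U_\infty$ from Section~\ref{sec:blocks}.

\subsection{Levels and tests}
For each $j\ge0$ we shall choose a space $Y_j$ of the form $Y(m)$, with alphabet $X_j$, group $W_j$ and parameter $n(j)$, where $n(j)$ is non-decreasing and unbounded. We shall also choose a block complex $D_j$ with a naming and an $n(j)$-equivalence $D_j\to Y_{j+1}$. Put $\Phi_j(Y)=(Y^{X_j})_{hW_j}$. Proposition~\ref{prop:model} then gives $n(j)$-equivalences
\[Y_j\to\Phi_j(D_j)\to\Phi_j(Y_{j+1}).\]
Let $\bY_j$ be the homotopy colimit of $Y_j\to\Phi_j(Y_{j+1})\to\Phi_j\Phi_{j+1}(Y_{j+2})\to\cdots$, and let $\Gamma_j=\pi_1\bY_j$. Then $\bY_j\simeq\Phi_j(\bY_{j+1})$, so
\begin{equation}\label{eq:wreath}
\Gamma_j=\Gamma_{j+1}\wr_{X_j}W_j.
\end{equation}
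Thus $\Gamma_j$ acts on the rooted tree with alphabets $X_j,X_{j+1},\dots$. Since $Y_j\to\bY_j$ is an $n(j)$-equivalence, $\Gamma_j$ is a quotient of $\pi_1Y_j$.

A \emph{test} is a pointed simplicial map $f\colon T\to Y_j$ from a triangulated sphere of positive dimension. If $\pi_1T\to W_j$ is trivial, then $f$ lifts to $D_j^{X_j}\times EW_j$ and has coordinates $f_x\colon T\to D_j$. Composing them with $D_j\to\Ex^tY_{j+1}$ gives tests $\Sd^tT\to Y_{j+1}$, the \emph{sections} of $f$. A test is \emph{active} if it is a loop that acts non-trivially on the tree. It \emph{dies} if it is null-homotopic in $\bY_j$. A test dies if all its sections do. Our aim is to make every test active or make it die.

\subsection{Stages}
The levels are grouped into consecutive finite \emph{stages} $s=0,1,\dots$. All levels of stage $s$ use the same data $n_s=s+2$, $U_s$, $A_s$ and $\Xi_s$ in Section~\ref{subsec:Y}, and only $m$ varies. These data are chosen as follows.

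Take finite subcomplexes $U_0\subseteq U_1\subseteq\cdots$ exhausting $U_\infty$, and let $G_s$ be the image of $\pi_1U_s$ in $\Lambda$. We require $G\le G_0$. With $c=c_{n_s}$ from Lemma~\ref{lem:approx}, we also require that $U_{s+1}$ contain a subcomplex
\[V_s=U_s\vee K^{\vee c}\]
whose fundamental group maps onto a free product $G_s*P^{*c}\le\Lambda$ in the natural way. This is possible by Lemma~\ref{lem:envelope}.

Enumerate $\Lambda$ and choose $\Lambda^i$ containing $G_s$ and the first $s$ elements. Choose a homomorphism $a_s$ from $\Lambda^i$ to a finite group $E_s$ that kills no non-trivial one of these elements. Let $A_s\ge E_s$ be given by Proposition~\ref{prop:finite} for $n_s$, and let $\Xi_s=A_s/E_s$.

Choose $m_s\ge2$ such that $D(m^2)$ has at most $|A_s|^m$ new blocks for all $m\ge m_s$. The levels of stage $s$ have $m=m_s,m_s^2,m_s^4,\dots$. At each of them except the last we take $D_j=D(m^2)$, with the map~\eqref{eq:D} and any naming. The first space of the stage receives the map
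\[e_s=(\id,a_s)\colon U_s\to U_s\times BA_s\subseteq Y(m_s).\]
At the last level of stage $s$, the map $D_j\to Y_{j+1}$ will restrict to $e_{s+1}$ on $U_s$.

Before choosing the last levels we record what follows from this. At every level of stage $s$, the subcomplex $U_s$ is mapped diagonally. So a loop in $U_s$ representing $g\in\Lambda$ has all its iterated sections equal to $g$. Through $e_s$ it acts on the letter at the first level of each stage $s'\ge s$ by $a_{s'}(g)$ on the digit $*$, and it fixes all other digits and letters.

\begin{lemma}\label{lem:payload}
\begin{enumerate}
\item If a loop in $U_s$ is non-trivial in $\Lambda$, then its image under $e_s$ is active. Otherwise its image dies.
\item Let $Y_j$ be the first space of stage $s+1$, and let $\psi\colon V_s\to Y_j$ agree with $e_{s+1}$ on $U_s$. Let $f\colon T\to V_s$ be a map from a sphere such that $\pi_1T\to\Lambda$ is trivial. Then $\psi f$ dies.
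\end{enumerate}
\end{lemma}
\begin{proof}
If $g\neq 1$, then $a_{s'}(g)\ne1$ for large $s'$, so the loop is active. Now let $T'\to U_s$ be a map from a finite connected complex with $\pi_1T'\to\Lambda$ trivial. Since $U_\infty$ is a $K(\Lambda,1)$, this map is null-homotopic in some $U_{s'}$. All $a_{s'}$ vanish on $\pi_1T'$, so after $e_s$ or $e_{s+1}$ the map is passed diagonally from each level to the next. It therefore becomes null-homotopic in stage $s'$. This proves (1).

For (2), lift $f$ to the cover of $V_s$ with deck group $G_s*P^{*c}$. This cover is a tree-like union, glued at points, of contractible copies of $\widetilde K$ and copies of the $G_s$-cover of $U_s$. By the previous paragraph, the map to $\bY_j$ is null-homotopic on every finite connected subcomplex of one of these pieces. It is thus null-homotopic on every finite subcomplex of the cover.
\end{proof}

\subsection{The last level of a stage}\label{subsec:last}
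There are countably many tests. We schedule them so that each is treated in some stage that starts at or after its level. Fix a stage $s$, write $n=n_s$, and let $Y'$ be the first space of stage $s+1$.

Apply Lemma~\ref{lem:approx}(2) to $e_{s+1}\colon U_s\to Y'$ to obtain an $n$-equivalence $D\to Y'$. For each union $Z$ of $U_s$ and at most $n$ carriers of $D$, fix maps
\[Z\xrightarrow{\ \varphi_Z\ }V_s\xrightarrow{\ \psi_Z\ }Y'\]
whose composite is homotopic relative to $U_s$ to the restriction of $D\to Y'$, and where $\varphi_Z$ is the identity on $U_s$. Apply Lemma~\ref{lem:approx}(1) to the different map $e_{s+1}\varphi_Z\colon Z\to Y'$ to obtain an $n$-equivalence $D_Z\to Y'$ with $Z\subseteq D_Z$. The finitely many complexes $D$ and $D_Z$ have width at most $2\kappa_0\le\kappa$. Let $N$ bound their numbers of blocks. None of this depends on the length of stage $s$.

Follow the scheduled test down the levels by taking sections. Since $t$ in~\eqref{eq:D} is independent of $m$, the sections at the $i$-th level of the stage have at most $L_0\theta^i$ simplices, for some constants $L_0$ and $\theta$. At this level $m=m_s^{2^i}$. We end the stage at a level $j$ with $i\ge1$ and
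\[m\ge(N+1)(\ell+1),\qquad\text{where }\ell=2\rho L_0\theta^i.\]
Choose $N$ elements of $\Omega$ any two of which differ in more than $\ell$ digits. Name the carriers of $D$ by these elements, in every track, and give all other elements the value $U_s$. If the test has turned out to be active at or above level $j$, take $D_j=D$ with this naming.

Otherwise consider a section $f\colon T\to Y_j$ of the test and a letter $x\in X_j$. Take $\Sigma$ from Lemma~\ref{lem:locality} and let $O$ be the orbit of $x$. As $|\Sigma|\le\ell$, the orbit $O$ meets at most one named element in each track. So $f_x$ lands in a union $Z=Z_O$ of $U_s$ and at most $n$ carriers. There are two cases.

\medskip\noindent\emph{Case 1: for all $f$ and $x$, the map $\varphi_Zf_x$ induces the trivial homomorphism $\pi_1T\to\Lambda$.} This is automatic if $\dim T\ge2$. Take $D_j=D$ with the above naming. The sections of $f$ are homotopic to the maps $\psi_Z\varphi_Zf_x$. They die by Lemma~\ref{lem:payload}(2), and so does the test.

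\medskip\noindent\emph{Case 2: for some $f$ and $x$, the loop $\varphi_Zf_x$ is non-trivial in $\Lambda$.} Take $D_j=D_Z$. In the $i$-th track keep the old names on the elements $y_i$ with $y\in O$, and use other elements of $\Omega$ to name all carriers of $D_Z$. There is room for this, as $|A_s|^m-|A_s|^\ell\ge N$. By Lemma~\ref{lem:locality}, the coordinate $f_x\colon T\to Z$ is unchanged. The section of $f$ at $x$ is now $e_{s+1}\varphi_Zf_x$. It is active by Lemma~\ref{lem:payload}(1), and so is the test.

\medskip
This completes the construction. Put $\Gamma=\Gamma_0$.

\begin{theorem}\label{thm:main}
The group $\Gamma$ is a just infinite branch group of type $\FP_\infty$, and $e_0$ induces an embedding $\iota\colon G\to\Gamma$.
\end{theorem}
\begin{proof}
Every element of $\Gamma_j$ is represented by a test, which is active or dies. So $\Gamma_j$ acts faithfully on its tree. For $k\ge2$, the group $\pi_k\bY_j$ is the direct limit of direct powers of the groups $\pi_kY_{j'}$, and every element of these dies. So $\bY_j$ is a $K(\Gamma_j,1)$.

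As $Y_j\to\bY_j$ is an $n(j)$-equivalence, the $\Gamma_j$-cover of $Y_j$ is $(n(j)-1)$-acyclic. Its chain complex consists of finitely generated free modules, so $\Gamma_j$ is of type $\FP_{n(j)}$. By~\eqref{eq:wreath}, $\Gamma$ has a subgroup of finite index that is a finite direct power of $\Gamma_j$. Hence $\Gamma$ is of type $\FP_{n(j)}$ for every $j$.

Also by~\eqref{eq:wreath}, $\Gamma$ is level transitive, and its $j$-th rigid level stabilizer is this power of $\Gamma_j$. So $\Gamma$ is a branch group. The groups $\Gamma_j$ are perfect. Every non-trivial normal subgroup of a branch group contains the derived subgroup of a rigid level stabilizer~\cite{Gri00}, so $\Gamma$ is just infinite. Finally, by Lemma~\ref{lem:payload}(1) the maps $\pi_1U_0\to\Gamma$ and $\pi_1U_0\to\Lambda$ have the same kernel. Thus $G\le G_0$ embeds in $\Gamma$.
\end{proof}

\section{Conjugacy classes}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
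By Theorem~\ref{thm:main} it remains to show that $\iota$ is a Frattini embedding. Let $h,k\in G$ and $\gamma\in\Gamma$ satisfy $\gamma^{-1}\iota(h)\gamma=\iota(k)$. Represent $h$ and $k$ by edge loops in $e_0(U_0)$, and $\gamma$ by an edge loop in $Y_0$. The concatenation $w=\gamma^{-1}hk_1$, where $k_1=\gamma k^{-1}$, is a test that is not active. So it falls under Case~1 at the last level $j$ of some stage $s$.

The element $\iota(k)$ fixes every vertex whose letters have the trivial coset $E_{s'}$ in the digit $*$. Let $v$ be such a vertex of level $j$. Then $\iota(h)$ fixes $\gamma(v)$. Sections are formed edge by edge, so the section of $w$ at $v$ is a concatenation $\gamma_v^{-1}h\gamma_vk^{-1}$. Here $h$ and $k$ are represented by loops in $U_s\subseteq Y_j$, because $j$ is not the first level of its stage.

Take $\Sigma$, $O$ and $Z$ for this section and any letter $x$, as in Section~\ref{subsec:last}. In the group
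\[\pi_1\bigl((Z^O)_{hA_s^\Sigma}\bigr)=\pi_1Z\wr_OA_s^\Sigma\]
the loops $h$ and $k$ become diagonal elements. Hence the coordinate of our section at $x$ has the form $g^{-1}hgk^{-1}$ with $g\in\pi_1Z$. In Case~1 its image under $\varphi_Z$ is trivial in $\Lambda$. So $h$ and $k$ are conjugate in $\Lambda$, and by Lemma~\ref{lem:envelope} they are conjugate in $G$.
\end{proof}

\section{The word problem}

\begin{proposition}\label{prop:effective}
If $G$ has solvable word problem and is effectively residually finite, then $\Gamma$ can be constructed with solvable word problem.
\end{proposition}
\begin{proof}
We check that every choice can be made by an algorithm. An automorphism is trivial if it fixes the generators, so the groups $\Lambda^i$ have solvable word problem, uniformly in $i$.

They are also uniformly effectively residually finite. Indeed, a finite quotient $\overline\Lambda$ of $\Lambda^i$ induces a homomorphism $\Lambda^{i+1}\to\Aut(\overline\Lambda*P*F_5)$, and each non-trivial element survives under one of these. The group $\overline\Lambda*P*F_5$ is finitely presented and residually finite. So its quotients by the intersections of all subgroups of bounded index can be listed, and they separate its automorphisms.

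Hence we can enumerate the blocks of $U_\infty$ and find $U_s$, $V_s$ and $a_s$. The group $A_s$ is found by exhaustive search, as the homology of a finite group is computable. The conclusions of Lemma~\ref{lem:approx} have finite simplicial witnesses. These are a deformation of the $n$-skeleton of the mapping cylinder into $D$, and the factorizations in part (2). So these complexes and maps are also found by search. The finitely many extension problems in Lemma~\ref{lem:local} can be listed, which makes $c$, $t$ and $m_s$ computable. Sections of tests are computable, and the word problem of $\Lambda$ decides between Cases~1 and~2.

The edges of $Y_0$ generate $\Gamma$. Given a word in them, run the construction until the corresponding test is treated. At that point we learn whether it is active or dies.
\end{proof}

\begin{proposition}\label{prop:converse}
A finitely generated branch group $\Gamma$ with solvable word problem is effectively residually finite.
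\end{proposition}
\begin{proof}
Fix a finite generating set. Call the following data a \emph{certificate}: finite subsets $S_1,\dots,S_r$ of $\Gamma$, and a permutation $\sigma_g\in\Sym(r)$ for each generator $g$, such that
\begin{enumerate}
\item $S_i$ and $S_l$ commute for $i\ne l$;
\item each $S_i$ contains two elements that do not commute;
\item $g\langle S_i\rangle g^{-1}=\langle S_{\sigma_g(i)}\rangle$ for all $g$ and $i$.
\end{enumerate}
Since the word problem is solvable, the certificates can be enumerated. By (1) and (2) the subgroups $\langle S_i\rangle$ are distinct. By (3) the assignment $g\mapsto\sigma_g$ therefore extends to a homomorphism $\Gamma\to\Sym(r)$.

The rigid stabilizers of the vertices of a level commute and are non-abelian. They are finitely generated, being direct factors of a subgroup of finite index. So they give a certificate whose homomorphism is the action on that level. A non-trivial element moves some vertex, so a search through the certificates finds a finite quotient in which it survives.
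\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Theorem~\ref{thm:A} and Proposition~\ref{prop:effective} show that (1) implies (3), and (3) clearly implies (2). Both properties in (1) pass to finitely generated subgroups, so Proposition~\ref{prop:converse} shows that (2) implies (1).
\end{proof}

\end{document}
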